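\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^1}
\newcommand{\C}{\mathcal C}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Nonlinear wakes and slowly decaying solitary waves]{Nonlinear wakes and slowly decaying solitary waves in 3-d gravity-capillary waves in deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A disturbance which moves over deep water faster than the slowest linear wave is accompanied by a steady pattern of waves. In three space dimensions these patterns have been studied since Kelvin, in the linear approximation and numerically. They decay only like $|x|^{-1/2}$, so that the nonlinearity is not perturbative at infinity, and their existence for the full water wave equations has remained open.

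In this article we construct them for gravity-capillary waves, at every speed between the minimum phase speed and the onset of three-wave resonances. We show that each small localized pressure generates a unique small outgoing wake. We find its far field, which carries a logarithmic phase correction, and we prove an exact formula for the wave resistance. At the same speeds we also obtain a new class of solitary waves. These are unforced, decay in all directions, have infinite energy, and depend on a freely chosen function on the circle.
\end{abstract}

\maketitle

\section{Introduction}

Steady water waves are flows which are at rest in a frame moving with a constant speed $c$. Two kinds of steady waves have an asymptotically flat surface: solitary waves, which travel on their own, and wakes, which accompany a moving disturbance.

In deep water the theory of both depends on how $c$ compares with the minimum phase speed $c_{\min}=(4g\sigma)^{1/4}$ of the linear waves. Below $c_{\min}$ no linear wave is steady. This is where the three dimensional solitary waves of Buffoni, Groves and Wahl\'en \cite{BGW} are found. Above $c_{\min}$, and so at all speeds if either gravity or surface tension is absent, the results have been negative. In two dimensions Ifrim and Tataru \cite{IT} showed that there are no pure gravity or pure capillary solitary waves, without assuming any rate of decay, and asked what happens in higher dimension; see also \cite{Craig,Hur}. In three dimensions Lokharu and Nilsson \cite{LN} have recently excluded gravity solitary waves in a class of finite energy solutions.

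There is however a basic difference between the two settings. In two dimensions the steady linear waves are periodic. In three dimensions they can spread, and then they decay like $|x|^{-1/2}$ while having infinite energy. The ship waves of Kelvin \cite{Kelvin} are of this type. This leads to two questions. Does a moving localized pressure generate a steady wake for the nonlinear equations? And do these equations have steady unforced solutions, faster than $c_{\min}$, which tend to zero at infinity?

Our aim here is to answer both questions affirmatively when gravity and surface tension are both present, for all the speeds above $c_{\min}$ at which the steady linear waves have no three-wave resonances. We do not treat higher speeds, nor the pure gravity and pure capillary cases; the obstacles there are described at the end of the paper.

The difficulty lies in the slow decay. The linear problem can be solved for general sources which decay faster than $|x|^{-3/2}$. The quadratic terms have size $|x|^{-1}$, and the cubic terms have size $|x|^{-3/2}$ and are resonant. Thus the solution is not asymptotic to a linear wave. This is reminiscent of modified scattering in one space dimension, but here there is no time variable: the waves leave in all directions, and the equation is nonlocal in both variables.

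\subsection{The Eulerian equations}
We consider an incompressible, irrotational fluid of unit density in the domain $\Omega=\{(x,y)\in\R^2\times\R:\ y<\eta(x)\}$. A given pressure $p$, which may be zero, acts on the surface and moves with speed $c>0$ in the $x_1$ direction. In the moving frame the velocity potential $\phi$ and the elevation $\eta$ solve
\begin{equation}\label{euler}
\left\{
\begin{aligned}
&\Delta\phi=0 &&\text{in }\Omega,\\
&\phi_y-\nabla\eta\cdot\nabla_x\phi=-c\,\partial_1\eta &&\text{on } y=\eta,\\
&-c\,\partial_1\phi+\frac12|\nabla\phi|^2+g\eta-\sigma\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}+p=0\quad &&\text{on } y=\eta.
\end{aligned}
\right.
\end{equation}
We work with classical solutions for which $\nabla\phi$ is bounded and tends to zero uniformly as $y\to-\infty$. Constants in $\phi$ are ignored.

We assume that $g,\sigma>0$ and choose the units so that $g=\sigma=1$. Then $c_{\min}^2=2$, and throughout the paper we fix a speed with
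\begin{equation}\label{speeds}
2<c^2<\frac{3}{\sqrt2}.
\end{equation}
Equivalently, the two roots $k_-<k_+$ of $k+k^{-1}=c^2$ satisfy $k_+<2k_-$. The upper endpoint, about $1.03\,c_{\min}$, is the speed of Wilton's ripples \cite{Wilton}. All constants may depend on $c$.

\subsection{Linear waves and the radiation condition}
Linearizing \eqref{euler} gives
\[
L(D)\eta=-p,\qquad L(\xi)=1+|\xi|^2-c^2\frac{\xi_1^2}{|\xi|},
\]
where $D=-i\nabla$ and $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$. As we check in Lemma~\ref{l:geom}, the zero set of $L$ is $\Sigma\cup(-\Sigma)$, where $\Sigma\subset\{\xi_1>0\}$ is a closed curve with curvature $\varkappa>0$.

We write $x=r\theta$ with $\theta\in\Sph$, and denote by $\xi^\pm(\theta)$ the point of $\Sigma$ where the outer normal is $\pm\theta$. The two phases
\[
\Phi_\pm(x)=x\cdot\xi^\pm(\theta),\qquad r\ge1,
\]
satisfy $\nabla\Phi_\pm=\xi^\pm$. We extend them smoothly to $r<1$, keeping the relation $\Phi_-(x)=-\Phi_+(-x)$. In the moving frame the group velocity is an outer normal to $\Sigma$. So $r^{-1/2}e^{i\Phi_+}$ is an outgoing wave and $r^{-1/2}e^{i\Phi_-}$ is an incoming one, see \cite{Lighthill}.

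We measure decay at the rate $r^{-\gamma}$ in three ways. With $\jx=(1+|x|^2)^{1/2}$ and $A_R=\{R\le\jx\le2R\}$, we set
\begin{gather*}
\|f\|_{L^\infty_\gamma}=\sup_x\,\jx^\gamma|f|,\qquad
\|f\|_{\C^k_\gamma}=\sup_x\,\jx^\gamma\|f\|_{C^{k,1/2}(\{|\cdot-x|\le1\})},\\
\|f\|_{B_\gamma}=\sup_{R\ge1}R^{\gamma-1}\|f\|_{L^2(A_R)}.
\end{gather*}
Thus $\C^k_\gamma\subset L^\infty_\gamma\subset B_\gamma$. We fix $\delta=\frac1{20}$. We also fix a multiplier $P$ whose symbol is smooth, equals $1$ near $\Sigma$, and is supported sufficiently close to $\Sigma$. Our radiation condition is
\[
(\nabla-i\nabla\Phi_+)P\eta\in B_{3/2-\delta}.
\]
This is a condition of Sommerfeld type, which allows outgoing waves and excludes incoming ones.

\subsection{Wakes, solitary waves and the existence results}
Our first result is about wakes.

\begin{theorem}\label{t:wake}
Assume \eqref{speeds}. There exist $d_0,\epsilon_0>0$ so that the following holds for every real pressure $p$ with $d:=\|p\|_{\C^0_{5/2}}\le d_0$.

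a) The equations \eqref{euler} have exactly one solution with
\begin{equation}\label{class}
\|\eta\|_{\C^2_{1/2}}+\|(\nabla-i\nabla\Phi_+)P\eta\|_{B_{3/2-\delta}}\le\epsilon_0.
\end{equation}
For this solution the left hand side is $O(d)$.

b) There is a continuous function $\alpha:\Sph\to\mathbb C$ so that, uniformly in $\theta$ and $r\geq 1$,
\[
\eta(r\theta)=\frac2{\sqrt r}\Re\Big[\alpha(\theta)\exp\Big(i\Phi_+(r\theta)+i\,\frac{q(\theta)|\alpha(\theta)|^2}{|\nabla L(\xi^+)|}\log r\Big)\Big]+O(d\,r^{-7/10}).
\]
Here $q$ is a real function which does not depend on $p$, and
\begin{equation}\label{born}
\alpha(\theta)=-\frac{e^{i\pi/4}\,\hat p}{\sqrt{2\pi\varkappa}\,|\nabla L|}\big(\xi^+(\theta)\big)+O(d^2).
\end{equation}

c) The wave resistance is given exactly by
\[
\int_{\R^2}p\,\partial_1\eta\,dx=\int_{\Sph}\xi_1^+\,|\nabla L(\xi^+)|\,|\alpha|^2\,d\theta .
\]
\end{theorem}

No symmetry is required of $p$. The coefficient $q$ is the one in the classical Stokes expansion and is positive, see \eqref{q}. Part c) is a nonlinear form of Havelock's formula \cite{Havelock}. Together with \eqref{born} it justifies, up to an error $O(d^3)$, the linear gravity-capillary wave resistance studied by Rapha\"el and de Gennes \cite{RdG}.

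For two dimensional flows, nonlinear waves generated by a moving pressure were constructed by Beale \cite{Beale}. For viscous fluids, where the linear waves are damped, there are results in all dimensions, beginning with Leoni and Tice \cite{LT}. Three dimensional inviscid gravity-capillary wakes were computed by P\u{a}r\u{a}u, Vanden-Broeck and Cooker \cite{PVC}, with an artificial viscosity in place of the radiation condition. We know of no earlier existence proof for a radiating three dimensional wake in the full inviscid equations, for any values of the physical parameters.

\bigskip

Next we turn to the unforced problem.

\begin{theorem}\label{t:sol}
Assume \eqref{speeds} and let $p=0$. There is a finite set $E\subset\Sph$ with the following property. Let $\Theta\subset\Sph\setminus E$ be compact, and let $a\in C^2(\Sph;\mathbb C)$ be supported in $\Theta$, with $d:=\|a\|_{C^2}$ small enough depending on $\Theta$. Then \eqref{euler} has a smooth solution with
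\[
\|\eta\|_{\C^2_{1/2}}\lesssim d,\qquad |\nabla\phi(x,y)|\lesssim d\,\jx^{-1/2}\langle y\rangle^{-1},
\]
and
\begin{equation}\label{asympt}
\eta(r\theta)=\frac2{\sqrt r}\Re\sum_\pm\alpha_\pm(\theta)\,e^{i\Phi_\pm(r\theta)+ib_\pm(\theta)\log r}+O(d\,r^{-7/10}).
\end{equation}
Here $\alpha_\pm$ and $b_\pm$ are continuous, $b_\pm=O(d^2)$ are real, and $\alpha_-=a+O(d^3)$. The incoming and outgoing fluxes are equal,
\[
\int_{\Sph}\xi_1^+|\nabla L(\xi^+)|\,|\alpha_+|^2\,d\theta=\int_{\Sph}\xi_1^-|\nabla L(\xi^-)|\,|\alpha_-|^2\,d\theta .
\]
\end{theorem}

For $a\neq0$ these are nontrivial solitary waves in the sense of \cite{IT}: they keep their shape and decay at infinity. Every sufficiently regular incoming pattern which avoids $E$ occurs to leading order. The known three dimensional solitary waves in deep water \cite{BGW} are slower than $c_{\min}$ and have finite energy. Those in Theorem~\ref{t:sol} are faster than $c_{\min}$, and $\eta\in L^s$ exactly when $s>4$. In particular they do not have the dipole far field which Wheeler \cite{Wheeler} established under stronger decay hypotheses. So in three dimensions an asymptotically flat steady wave need not have finite energy. In the two dimensional problems of \cite{IT}, by contrast, finite energy is derived from the equations.

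\bigskip

The closest results from the point of view of the analysis concern the nonlinear Helmholtz equation, see Guti\'errez \cite{Gut}, Ev\'equoz \cite{Ev} and Gell-Redman, Hassell, Shapiro and Zhang \cite{GHSZ}. Those papers treat short range nonlinearities; in the plane \cite{GHSZ} requires degree at least six. Our use of the operators $\jx(\nabla-i\nabla\Phi_\pm)$ is a first order version of the module regularity in \cite{GHSZ}. The splitting of $\eta$ into resonant and nonresonant frequencies is as in \cite{BGW}. The combination of a slowly growing vector field bound with a uniform bound obtained from an ODE along rays comes from the theory of modified scattering \cite{HN,ITnls}.

What allows these ideas to work together is that one derivative of the amplitudes turns out to be enough. At this level every Fourier multiplier in the equations acts, up to an acceptable error, as multiplication by its value at the local frequency. Further, the amplitudes can be truncated pointwise. After this truncation the problem is solved by contraction, and the ODE along rays then shows that the truncation is inactive.

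In the next section we reduce \eqref{euler} to an equation for the frequencies near $\Sigma$. Sections~\ref{s:lin} and~\ref{s:non} deal with its linear and nonlinear parts. The two theorems are proved in the last section.

\section{The reduction to the resonant frequencies}

\subsection{Resonances}
For $j=(j_+,j_-)\in\Z^2$ we write $|j|=|j_+|+|j_-|$ and
\[
\Phi_j=j_+\Phi_++j_-\Phi_-,\qquad \xi^j=j_+\xi^++j_-\xi^- .
\]

\begin{lemma}\label{l:geom}
a) The zero set of $L$ is $\Sigma\cup(-\Sigma)$, where $\Sigma$ is a closed analytic curve with positive curvature in the strip $k_-\le\xi_1\le k_+$. On $\Sigma$ the vector $\nabla L$ is a nonzero outer normal.

b) If $1\le|j|\le4$ then $\xi^j(\theta)\ne0$ for all $\theta$.

c) There is a finite set $E\subset\Sph$ so that $L(\xi^j(\theta))\ne0$ for $2\le|j|\le4$ and $\theta\notin E$. If $j_-=0$ then this holds for all $\theta$.
\end{lemma}

\begin{proof}
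a) With $\omega(k)=\sqrt{k+k^3}$ we have $|\xi|L=\omega(|\xi|)^2-c^2\xi_1^2$. Suppose that $\xi\neq0$ and $\omega(|\xi|)\le c\xi_1$. Then $k_-\le|\xi|\le k_+$, so $k_-=\omega(k_-)/c\le\xi_1\le k_+$. By \eqref{speeds} we have $k_->\frac12$. The sign of $\omega''$ is that of $3k^4+6k^2-1$, which is positive for $k>\frac12$. Hence $\omega(|\xi|)-c\xi_1$ has positive definite Hessian in $\{\xi_1>\frac12\}$. It is negative at $(1,0)$, and a) follows.

b) The ratio $\xi_1^+/\xi_1^-$ lies in $(\frac12,2)$. For $|j|\le4$ the equation $\xi^j_1=0$ therefore forces $j_+=-j_-$. But $\xi^+\ne\xi^-$.

c) The case $j_-=0$ follows from $2k_->k_+$. By b) the function $L(\xi^j(\theta))$ is analytic, so it is enough to find one $\theta$ where it is not zero. Take $\theta=e_2$. By symmetry $\xi_1^+=\xi_1^-$, so $\xi^j\in\pm\Sigma$ requires $j_++j_-=\pm1$. In that case $\pm\xi^j$ is a third point on the line through $\xi^+$ and $\xi^-$, and it cannot belong to $\Sigma$.
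\end{proof}

We now fix several cutoffs. Let $\zeta$ be a smooth real function on $\R^2$ which for $r\ge1$ depends only on $\theta$, equals $1$ on $\Theta$ and vanishes near $E$. For Theorem~\ref{t:wake} we take $\zeta=0$.

Given a point of $\Sigma$, we choose orthonormal coordinates $x=(t,z)$, $\xi=(\tau,k)$, with the $t$ axis along the outer normal at that point. In a small open rectangle $I\times I'$ around the point, contained in $\{\xi_1>\frac12\}$, we have
\begin{equation}\label{patch}
L=\lambda(\xi)\,(\tau-h(k)),\qquad \lambda>0,\quad h:I'\to I,\quad |h'|\le\tfrac1{10},\quad h''<0.
\end{equation}
We cover $\Sigma$ by finitely many such rectangles. By Lemma~\ref{l:geom} and $k_+<2k_-$, their union contains a neighborhood $\mathcal N$ of $\Sigma$ such that
\begin{gather}
\mathcal N\cap(\pm\mathcal N\pm\mathcal N)=\emptyset\quad\text{for all choices of signs},\label{no3}\\
\xi^j(\theta)\notin\mathcal N\quad\text{if } 2\le|j|\le4,\text{ and either } j_-=0\text{ or }\zeta(\theta)\neq0.\label{no4}
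\end{gather}
Finally we choose real functions $\chi_0,\dots,\chi_3\in C_c^\infty(\mathcal N)$ with $\chi_0=1$ near $\Sigma$ and $\chi_{l+1}=1$ near $\supp\chi_l$. The operator in the radiation condition is $P=\chi_0(D)$.

\subsection{Fourier multipliers}
We call a symbol $m$ \emph{admissible} if it is smooth away from the origin and $|\partial^\mu(m-m(0))|\lesssim_\mu|\xi|^{1-|\mu|}$ for $|\xi|\le1$. If it also has compact support, then a dyadic decomposition shows that its kernel is $O(\jx^{-3})$, together with all derivatives.

Convolution with such a kernel is bounded on $L^\infty_\gamma$ and on $B_\gamma$ for $0\le\gamma\le\frac52$. An $L^2$ bounded convolution with a kernel $O(\jx^{-2})$ is bounded on $B_\gamma$ for $0<\gamma<2$. To check either statement on $A_R$, one uses the unweighted bound for the part of the input in $\jx\approx R$, and the kernel bound for the rest.

Let $\Psi$ be smooth, real, and homogeneous of degree one for $r\ge1$. We define
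\[
\|f\|_{Y_\gamma(\Psi)}=\|f\|_{B_\gamma}+\|(\nabla-i\nabla\Psi)f\|_{B_{\gamma+1}},\qquad Y^\pm_\gamma=Y_\gamma(\Phi_\pm).
\]

\begin{lemma}\label{l:mult}
a) Let $m\in C_c^\infty$ and $\gamma\ge0$. Then $m(D)$ maps both $Y_\gamma(\Psi)$ and $B_{\gamma+1}$ into $Y_\gamma(\Psi)$, and
\begin{equation}\label{freeze}
\|m(D)f-m(\nabla\Psi)f\|_{B_{\gamma+1}}\lesssim\|f\|_{Y_\gamma(\Psi)}.
\end{equation}

b) The bound \eqref{freeze} also holds for admissible $m$ with compact support in two cases: if $\nabla\Psi\neq0$ for $r\ge1$ and $0\le\gamma\le\frac32$, or if $\Psi=0$ and $0\le\gamma<1$.

c) Let $\ell=\chi_3L$ and $\gamma\geq 0$. Then $\|[\ell(D),\zeta]f\|_{B_{\gamma+2}}\lesssim\|f\|_{Y^-_\gamma}$.
\end{lemma}

\begin{proof}
a) Let $K$ be the kernel of $m(D)$, and write $f=e^{i\Psi}b$. Since
\[
|\Psi(x-x')-\Psi(x)+x'\cdot\nabla\Psi(x)|\lesssim\langle x'\rangle^2\jx^{-1},
\]
the difference in \eqref{freeze} is pointwise bounded by a multiple of
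\[
\int|K(x')|\Big(|x'|\int_0^1|\nabla b(x-sx')|\,ds+\langle x'\rangle^2\jx^{-1}|b(x)|\Big)dx'.
\]
Translations have polynomially growing norms on $B_{\gamma+1}$ and $K$ is a Schwartz function, so \eqref{freeze} follows. The mapping properties hold because $[\nabla\Psi,m(D)]$ maps $B_\gamma$ into $B_{\gamma+1}$, while $m(D)$ and $\nabla m(D)$ are bounded on $B_{\gamma+1}$.

b) Let $\chi_*$ be a smooth cutoff to a small neighborhood of the origin. By a) it is enough to consider $m_*=(m-m(0))\chi_*$. In the first case a) gives $\chi_*(D)f\in B_{\gamma+1}$, hence $m_*(D)f\in B_{\gamma+1}$, while $m_*(\nabla\Psi)=0$ for $r\ge1$. In the second case we write $m_*=\sum m_l\xi_l$ with $m_l=m_*\xi_l|\xi|^{-2}$. The symbols $m_l$ are bounded and their kernels are $O(\jx^{-2})$, so they act on $B_{\gamma+1}$.

c) Expanding $\zeta(x-x')$ to second order we get
\[
[\ell(D),\zeta]f=-i\nabla\zeta\cdot(\nabla\ell)(D)f \pmod{B_{\gamma+2}}.
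\]
By a) we can replace $(\nabla\ell)(D)$ by $(\nabla\ell)(\nabla\Phi_-)$. For $r\geq 1$ this vector is parallel to $\theta$, and so it is orthogonal to $\nabla\zeta$.
\end{proof}

\subsection{The equation for the surface}
By an \emph{elementary expression} of degree $n$ we mean an $n$-linear operator built from its arguments by products and admissible multipliers. We apply these only to bounded functions with spectrum in a fixed compact set. So the multipliers can always be cut off outside a large ball.

\begin{lemma}\label{l:surface}
If $\eta$ is small in $\C^2_0$, then the first two equations in \eqref{euler} determine $\nabla\phi$ uniquely, and the third one becomes
\begin{equation}\label{surface}
L(D)\eta=N(\eta)-p,\qquad N(\eta)=\sum_{n\ge2}N_n(\eta,\dots,\eta).
\end{equation}
The operators $N_n$ are real, symmetric and $n$-linear, and they commute with the reflection $x\to-x$. They satisfy
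\begin{equation}\label{multi}
\|N_n(\eta_1,\dots,\eta_n)\|_{\C^0_\gamma}\le C^n\prod_l\|\eta_l\|_{\C^2_{\gamma_l}},\qquad \gamma_l\ge0,\quad\gamma=\sum_l\gamma_l\le\tfrac52 .
\end{equation}
On functions with compact spectrum, $N_2,N_3,N_4$ are finite sums of elementary expressions.
\end{lemma}

\begin{proof}
{\bf STEP 1.} We first solve for $\phi$. Let $\vartheta(y)$ be smooth, equal to $1$ near $0$ and to $0$ for $y\le-1$. Set $\tilde\phi(x,y)=\phi(x,y+\vartheta(y)\eta(x))$ for $y\le0$. The first two equations become
\[
\Delta\tilde\phi=\dv H\ \text{ in } y<0,\qquad \tilde\phi_y=H_3\ \text{ on } y=0,
\]
where
\[
H=H^0(\eta)-\mathcal A\nabla\tilde\phi,\qquad H^0(\eta)=c\,(\vartheta'\eta,\,0,\,-\vartheta\,\partial_1\eta).
\]
The matrix $\mathcal A$ is an analytic function of $(\vartheta'\eta,\vartheta\nabla\eta)$ which vanishes at zero. In particular $H$ is supported in the slab $-1\le y\le0$.

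For a given $H$ we write the solution of this Neumann problem as $\nabla\tilde\phi=\Pi H$. Off the diagonal the kernel of $\Pi$ consists of second derivatives of the Neumann function of the half-space. It is therefore bounded by the distance to the power $-3$. We split $H$ into pieces of unit size, and use Schauder estimates near each piece and the kernel bound away from it. This shows that $\Pi$ is bounded in the $\C^1_\gamma$ norm on the slab for $0\le\gamma\le\frac52$, and that
\begin{equation}\label{deep}
|\Pi H(x,y)|\lesssim\jx^{-\gamma}\langle y\rangle^{-1}\|H\|_{\C^1_\gamma},\qquad0\le\gamma\le1 .
\end{equation}
By reflection and Liouville's theorem, there is no other solution whose gradient is bounded and decays as $y\to-\infty$. Hence
\[
\nabla\tilde\phi=\sum_{l\ge0}(-\Pi\mathcal A)^l\,\Pi H^0(\eta).
\]
We expand $\mathcal A$ in a power series and insert the result in the third equation. Weights add under multiplication, so we obtain \eqref{multi}. The linear part of the velocity is
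\begin{equation}\label{linvel}
\Pi H^0(\eta)=-c\,e^{y|D|}\big(|D|^{-1}\nabla\partial_1\eta,\ \partial_1\eta\big),
\end{equation}
which gives the operator $L(D)$. The symmetry of $N$ comes from the invariance of the equations under $(\eta,\phi)\to(\eta(-x),-\phi(-x,y))$.

\medskip
{\bf STEP 2.} We now identify the first Taylor coefficients, in the spirit of \cite{CS}. Let $\eta=s\eta_0$, with $\eta_0$ bounded and of compact spectrum. If $Q:\R^2\to\R^2$ is also bounded and of compact spectrum, then
\[
V=e^{y|D|}\big(|D|^{-1}\nabla\dv Q,\ \dv Q\big)
\]
is the gradient of a harmonic function on $\R^3$, and $V\to0$ as $y\to-\infty$. Denoting by $V'$ its horizontal part, we have
\[
(V_3-\nabla\eta\cdot V')|_{y=\eta}=\dv\Big(Q-\int_0^\eta V'\,dy\Big).
\]
We solve the equation
\[
Q=-c\,\eta\,e_1+\sum_{l\ge0}\frac{\eta^{l+1}}{(l+1)!}\,|D|^{l-1}\nabla\dv Q
\]
recursively in powers of $s$, and keep the terms of degree at most four. Then $V$ satisfies the kinematic condition with an error $\dv Q'$, where $Q'=O(s^5)$ in $\C^2_0$. Step 1, with $(-\vartheta'Q',\vartheta\dv Q')$ in place of $H^0$, gives $V-\nabla\phi=O(s^5)$ on the surface. It remains to expand $V(x,\eta(x))$ in powers of $s$. All the multipliers which occur are homogeneous of degree at least one, hence admissible.
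\end{proof}

\subsection{Eliminating the nonresonant frequencies}
Let $\chi(\xi)=\chi_1(\xi)+\chi_1(-\xi)$ and $M=(1-\chi)/L$. The symbol $M$ is real, even and admissible, and it is of order $-2$ at infinity. So $M(D)$ maps $\C^0_\gamma$ into $\C^2_\gamma$ for $0\le\gamma\le\frac52$.

For small $w\in\C^2_0$ and $p\in\C^0_0$, the equation
\begin{equation}\label{v-eq}
v=M(D)\big(N(w+v)-p\big)
\end{equation}
has a unique small solution $v=v(w,p)\in\C^2_0$, by contraction. We set
\[
F(w,p)=N(w+v(w,p))-p .
\]
If $u$ has compact spectrum and solves the \emph{reduced equation}
\begin{equation}\label{reduced}
L(D)u=\chi_1(D)F(w,p),\qquad w=2\Re u,
\end{equation}
then $\eta=w+v(w,p)$ solves \eqref{surface}. Conversely, if $\eta$ is a small solution of \eqref{surface}, then $u=\chi_1(D)\eta$ and $v=(1-\chi(D))\eta$ solve \eqref{reduced} and \eqref{v-eq}.

Iterating \eqref{v-eq} expands $v$ and $F$ in power series in $(w,p)$. Their terms satisfy weighted bounds as in \eqref{multi}, for every distribution of the weights. Indeed, their norms are majorized by the Taylor coefficients in $\epsilon$ of the analytic solution of the scalar equation $s=C\epsilon+C\sum_{n\ge2}C^n(\epsilon+s)^n$. We write
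\begin{equation}\label{F-exp}
F(w,p)=-p+F_2(w)+F_3(w)+F_4(w)+F^\sharp(w,p),
\end{equation}
where $F_n$ has degree $n$. Each term of $F^\sharp$ is at least quadratic, and contains either $p$ or at least five factors of $w$. So if $w,w'$ have size $O(\epsilon)$ in $\C^2_{1/2}$ and $p$ has size $O(\epsilon)$ in $\C^0_{5/2}$, then
\begin{equation}\label{sharp}
\begin{gathered}
\|v\|_{\C^2_1}\lesssim\epsilon,\qquad \|F^\sharp(w,p)\|_{\C^0_{5/2}}\lesssim\epsilon^2,\\
\|F^\sharp(w,p)-F^\sharp(w',p)\|_{\C^0_{5/2-\delta}}\lesssim\epsilon\|w-w'\|_{\C^2_{1/2-\delta}} .
\end{gathered}
\end{equation}

On functions with compact spectrum, $F_2,F_3,F_4$ are finite sums of elementary expressions. They are real operators and commute with $x\to-x$, so their symmetric multilinear symbols are real. Finally, \eqref{no3} gives
\begin{equation}\label{noquad}
\chi_1(D)F_2(w)=0\qquad\text{if }\supp\hat w\subset\mathcal N\cup(-\mathcal N).
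\end{equation}

\section{The linear equation}\label{s:lin}

Here we invert $L(D)$ near $\Sigma$. The sources may decay more slowly than $r^{-3/2}$, provided that they oscillate with the phase $\Phi_\pm$. We denote $\mu_\pm(\theta)=\pm|\nabla L(\xi^\pm(\theta))|^{-1}$.

\begin{proposition}\label{p:lin}
There are linear operators $K_\pm$ with the following properties, for each $0<\nu<\frac14$. Let $f=f_0+f_1$, where $f_0$ is continuous and
\[
\|f_0\|_{Y^\pm_{3/2-\nu}}+\|f_1\|_{B_{5/2-\nu}}\le1 .
\]

a) The function $u=K_\pm f$ has compact spectrum in $\{\xi_1>0\}$, and
\[
L(D)u=\chi_3(D)f,\qquad \|u\|_{Y^\pm_{1/2-\nu}}+\sup_{r\le1}|u|\lesssim1 .
\]

b) There is a continuous function $\alpha^0=O(1)$, depending linearly on $(f_0,f_1)$, so that for $r\ge1$
\begin{equation}\label{ray}
r^{1/2}(e^{-i\Phi_\pm}u)(r\theta)=\alpha^0(\theta)+i\mu_\pm(\theta)\int_1^rs^{1/2}(e^{-i\Phi_\pm}f_0)(s\theta)\,ds+O(r^{\nu-1/4}).
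\end{equation}
If $f_0=0$ then
\begin{equation}\label{far}
\alpha^0(\theta)=\frac{e^{\pm i\pi/4}\,\hat f_1}{\sqrt{2\pi\varkappa}\,|\nabla L|}\big(\xi^\pm(\theta)\big).
\end{equation}

c) If $u\in Y^\pm_{1/2-\nu}$ has compact spectrum in $\{\xi_1>0\}$ and $L(D)u=0$, then $u=0$.
\end{proposition}

\begin{proof}
The map $f(x)\to\overline{f(-x)}$ commutes with real multipliers and exchanges the two signs. So we consider only $\Phi=\Phi_+$. We write $\chi_3$ as a finite sum of smooth functions $\chi^\flat$, each compactly supported in one of the rectangles \eqref{patch}. We define $K_+f$ as the sum of the corresponding functions $u^\flat$ below. In this proof $\|\cdot\|$ is the norm of $L^2_z$.

\medskip
{\bf STEP 1.} We turn the equation into an evolution in $t$. Choose $\psi_0,\psi_1\in C_c^\infty(I')$, with $\psi_0=1$ near the projection of $\supp\chi^\flat$ and $\psi_1=1$ near $\supp\psi_0$. Choose also a compact interval $I''\subset I'$ which contains $\supp\psi_1$ in its interior. Set
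\[
m=\chi^\flat/\lambda,\qquad g=m(D)f,\qquad J=z+t\,(\psi_1h')(D_z).
\]
By Lemma~\ref{l:mult},
\begin{equation}\label{g1}
\|g\|_{Y^+_{3/2-\nu}}+\|g-m(\nabla\Phi)f_0\|_{B_{5/2-\nu}}\lesssim1 .
\end{equation}
If $r\ge1$ and $m(\nabla\Phi)\ne0$, then $x$ is a positive multiple of the normal $(1,-h'(\Phi_z))$. So $z+th'(\Phi_z)=0$, and $x$ lies in the cone $\mathcal K=\{|z|\le t/10\}$. Applying \eqref{freeze} to both terms of $Jg=z\,m(D)f+t\,(h'm)(D)f$, we see that their leading parts cancel. Thus
\begin{equation}\label{g2}
\|g\|_{B_{3/2-\nu}}+\|Jg\|_{B_{3/2-\nu}}+\|1_{\R^2\setminus\mathcal K}\,g\|_{B_{5/2-\nu}}\lesssim1 .
\end{equation}
A function in $B_\gamma$ has $L^1_tL^2_z$ norm $O(R^{3/2-\gamma})$ on $A_R$. Hence the integral
\[
u^\flat(t)=i\int_{-\infty}^t\psi_0(D_z)e^{i(t-s)h(D_z)}g(s)\,ds
\]
converges in $L^2_z$, and
\begin{equation}\label{past}
\|u^\flat(t)\|\lesssim\langle t\rangle^{\nu-1},\qquad t\le0 .
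\end{equation}
We have $(D_t-h(D_z))u^\flat=g$. The spectrum of $u^\flat$ lies in the union of $\supp\chi^\flat$ and the graph of $h$ over $\supp\psi_0$. Therefore $L(D)u^\flat=\chi^\flat(D)f$.

\medskip
{\bf STEP 2.} We prove the bounds in a). Fix $\rho\ge2$, and let $\Lambda$ be a smooth cutoff which equals $1$ for $r\le10$ and $0$ for $r\ge20$. Split $g=g'+g''$ with $g'=\Lambda(x/\rho)g$, and correspondingly $u^\flat=u'+u''$.

The commutator $[J,\Lambda(x/\rho)]$ is uniformly bounded in $L^2_z$ and vanishes for $|t|\geq20\rho$. For $t\le4\rho$ the support of $g''$ is outside $\mathcal K$. So \eqref{g2} gives
\begin{equation}\label{g3}
\int(\|g'\|+\|Jg'\|)\,dt\lesssim\rho^\nu,\qquad\int_{-\infty}^{4\rho}\|g''\|\,dt\lesssim\rho^{\nu-1}.
\end{equation}
Since $J$ commutes with $D_t-h(D_z)$ and $[J,\psi_0(D_z)]$ is bounded, it follows that
\begin{equation}\label{energy}
\|u'(t)\|+\|Ju'(t)\|\lesssim\rho^\nu,\qquad\|u''(t)\|\lesssim\rho^{\nu-1},\qquad t\le4\rho .
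\end{equation}
This proves the $B_{1/2-\nu}$ bound. By Bernstein's inequality it also proves all the required bounds on compact sets.

It remains to estimate $(D-\nabla\Phi)u^\flat$. Let $\Xi(k)=(h(k),k)$. Because $D_tu^\flat=h(D_z)u^\flat+g$, it is enough to bound $(\Xi(D_z)-\nabla\Phi)u^\flat$ by $\rho^{\nu-1}$ in $L^2_z$, on each $t$ slice of the annulus $\rho/2\le r\le2\rho$. For $t\le-\rho/4$ this follows from \eqref{past}, and for $u''$ it follows from \eqref{energy}. For $u'$ and $t\ge-\rho/4$ we introduce the symbol
\[
\beta(x,k)=\psi_1(k)\,\frac{\Xi(k)-\nabla\Phi(x)}{z+th'(k)} .
\]
Call the direction of $x$ \emph{stationary} if $t>0$ and $z=-th'(k_0)$ for some $k_0\in I''$. In this case $\nabla\Phi(x)=\Xi(k_0)$ and the denominator is $t(h'(k)-h'(k_0))$, so the quotient is smooth. Otherwise the denominator has size $\gtrsim\rho$ on $\supp\psi_1$. In both cases $|\partial_k^l\beta|\lesssim_l\rho^{-1}$. Integrating by parts in $k$ we obtain
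\[
(\Xi(D_z)-\nabla\Phi)u'=\beta(x,D_z)Ju'+i(\partial_k\beta)(x,D_z)u' .
\]
The two operators on the right have kernels $O(\rho^{-1}\langle z-z'\rangle^{-2})$. So \eqref{energy} completes the proof of a).

\medskip
{\bf STEP 3.} We prove b). If $\theta$ is not stationary, then the same argument with the symbol $\psi_1/(z+th')$, together with Bernstein's inequality, gives $u^\flat(r\theta)=O(r^{\nu-1})$. Also $m(\xi^+(\theta))=0$ for such $\theta$.

Let now $\theta=(\theta_t,\theta_z)$ be stationary, with frequency $k_0$. Suppose that $b(z)$ has spectrum in $\supp\psi_0$, and let $V_b=e^{-ith}\hat b$, so that $\|V_b\|_{H^1}\approx\|b\|+\|Jb\|$. We claim that at $z=-th'(k_0)$ we have
\begin{equation}\label{phase}
t^{1/2}e^{-i\Phi}b=\frac{e^{-i\pi/4}}{\sqrt{2\pi|h''(k_0)|}}\,V_b(k_0)+O\big(t^{-1/4}(\|b\|+\|Jb\|)\big).
\end{equation}
Indeed, $2\pi b=\int e^{i(th+zk)}V_b\,dk$, and a smooth change of variable turns the phase into $\Phi-ts^2$. Then \eqref{phase} follows from
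\[
\Big|\int e^{-its^2}G\,ds-e^{-i\pi/4}\sqrt{\frac\pi t}\,G(0)\Big|\lesssim t^{-1/2}\int\min\Big(1,\frac{s^2}t\Big)|\hat G(s)|\,ds\lesssim t^{-3/4}\|G'\|_{L^2}.
\]

We apply \eqref{phase} to $u'(t)$ and to $\psi_0(D_z)g'(t)$, which are related by $\partial_tV_{u'}=iV_{\psi_0(D_z)g'}$. Along the ray, for $\rho\le r_1\le r_2\le2\rho$ and $t_l=r_l\theta_t$, the bounds \eqref{g3} and \eqref{energy} yield
\[
\Big[t^{1/2}e^{-i\Phi}u'\Big]_{t_1}^{t_2}=i\int_{t_1}^{t_2}t^{1/2}e^{-i\Phi}\,\psi_0(D_z)g'\,dt+O(\rho^{\nu-1/4}).
\]
By the same bounds and Bernstein's inequality, we may replace $u'$ by $u^\flat$ and $\psi_0(D_z)g'$ by $g$, at a cost $O(\rho^{\nu-1/2})$. By \eqref{g1}, both $g-m(\nabla\Phi)f_0$ and its gradient belong to $B_{5/2-\nu}$. The trace of this function on our segment is therefore $O(\rho^{\nu-3/2})$ in $L^2$. So we may further replace $g$ by $m(\xi^+)f_0$ at the same cost. We arrive at
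\[
\Big[r^{1/2}e^{-i\Phi}u^\flat\Big]_{r_1}^{r_2}=i\,\theta_t\,m(\xi^+)\int_{r_1}^{r_2}r^{1/2}e^{-i\Phi}f_0\,dr+O(\rho^{\nu-1/4}),
\]
which now holds for every $\theta$. At $\xi^+$ we have $\lambda=\theta_t|\nabla L|$, so the coefficients $\theta_tm(\xi^+)$ add up to $\mu_+$. Summation over dyadic $\rho$ proves \eqref{ray}, with $\alpha^0$ a uniform limit of continuous functions.

If $f_0=0$ then $g\in L^1$, and $V_{u'}(t,k_0)\to i\hat g(\xi^+)$ as $t\approx\rho\to\infty$. Since $\varkappa=|h''|\theta_t^3$, the formula \eqref{far} follows from \eqref{phase}.

\medskip
{\bf STEP 4.} For c), the function $\chi^\flat(D)u$ solves the homogeneous equation for $D_t-h(D_z)$. By \eqref{freeze}, outside $\mathcal K$ it belongs to $B_{3/2-\nu}\subset L^2$. So it is square integrable in each half-plane $t<T$. Its $L^2_z$ norm is conserved, hence zero. As the spectrum of $u$ lies in $\Sigma$, we conclude that $u=\chi_3(D)u=0$.
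\end{proof}

\section{The nonlinear terms}\label{s:non}

We will look for $w$ in the form
\[
w(U)=2\Re\chi_2(D)(U_++\zeta U_-),
\]
where $U_+$ is outgoing and $U_-$ is incoming. For $\beta\in\{0,\delta\}$ we denote by $X_\beta$ the space of continuous pairs $U=(U_+,U_-)$ with finite norm
\[
\|U\|_{X_\beta}=\sum_\pm\Big(\|U_\pm\|_{L^\infty_{1/2-\beta}}+\|(\nabla-i\nabla\Phi_\pm)U_\pm\|_{B_{3/2-\delta-\beta}}\Big).
\]
Solutions are measured in $X_0$. Their differences are measured in $X_\delta$, since the phases of two solutions drift apart logarithmically. The map $U\to w(U)$ is bounded from $X_\beta$ into $\C^2_{1/2-\beta}$.

Let $\mathfrak f$ be the symmetric symbol of $F_3$. Writing $\xi^\pm$ for $\nabla\Phi_\pm(x)$, we define
\[
\begin{aligned}
W_+&=3\mathfrak f(\xi^+,\xi^+,-\xi^+)|U_+|^2+6\mathfrak f(\xi^+,\xi^-,-\xi^-)|\zeta U_-|^2,\\
W_-&=3\mathfrak f(\xi^-,\xi^-,-\xi^-)|\zeta U_-|^2+6\mathfrak f(\xi^-,\xi^+,-\xi^+)|U_+|^2 .
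\end{aligned}
\]
These potentials are real, and for $r\ge1$ their coefficients depend only on $\theta$. The next result shows that they account for the whole long range part of the nonlinearity.

\begin{proposition}\label{p:non}
Let $\|U\|_{X_0}+\|p\|_{\C^0_{5/2}}\lesssim\epsilon$, with $\epsilon$ small. Then
\[
\chi_1(D)F(w(U),p)=W_+U_++\zeta W_-U_--\chi_1(D)p+G,
\]
where
\[
\|W_\pm U_\pm\|_{Y^\pm_{3/2-\delta}\cap L^\infty_{3/2}}\lesssim\epsilon^3,\qquad\|G\|_{B_{5/2-\delta}}\lesssim\epsilon^2 .
\]
If $U'$ is another such pair, with the same $p$, then
\[
\|W_\pm U_\pm-W'_\pm U'_\pm\|_{Y^\pm_{3/2-2\delta}\cap L^\infty_{3/2-\delta}}+\|G-G'\|_{B_{5/2-2\delta}}\lesssim\epsilon\|U-U'\|_{X_\delta}.
\]
\end{proposition}

\begin{proof}
By \eqref{sharp} and \eqref{noquad} we need only consider $F_3$ and $F_4$. We prove multilinear bounds, which cover differences as well.

Let $\mathcal E$ be an elementary expression of degree $n$, evaluated at $w(U^1),\dots,w(U^n)$. We assume that $\|U^l\|_{X_{\beta_l}}\le1$ and $\beta:=\sum\beta_l\le\delta$. To each argument we associate the four components $U^l_+$, $\zeta U^l_-$ and their conjugates, with local frequencies $\nabla\Phi_+$, $\nabla\Phi_-$ and their negatives. Choose one component for each argument, and multiply their product by the symbol of $\mathcal E$ at their local frequencies. We denote by $\mathcal E_0$ the sum of these monomials over all choices.

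Admissible symbols are locally Lipschitz. So the coefficients in $\mathcal E_0$ are bounded, with gradients $O(\jx^{-1})$. By the Leibniz rule each monomial is bounded in
\[
L^\infty_{n/2-\beta}\cap Y_{n/2-\delta-\beta}(\Phi_j)\qquad\text{for some $j$ with } |j|\le n,\quad |j|\equiv n\ \ (\mathrm{mod}\ 2).
\]
We claim that for $n\le3$ we have
\begin{equation}\label{tree}
\|\mathcal E\|_{L^\infty_{n/2-\beta}}+\|\mathcal E-\mathcal E_0\|_{B_{n/2+1-\delta-\beta}}\lesssim1 .
\end{equation}
For $\mathcal E=w(U^1)$ this is Lemma~\ref{l:mult}~a). The bound passes to products of any degree, because
\[
\mathcal E\mathcal E'-\mathcal E_0\mathcal E_0'=(\mathcal E-\mathcal E_0)\mathcal E'+\mathcal E_0(\mathcal E'-\mathcal E_0').
\]
For $n\le3$ it is also preserved by admissible multipliers. These are bounded on the two spaces in \eqref{tree}, and Lemma~\ref{l:mult}~b) applies to each monomial with $\gamma=\frac n2-\delta-\beta$. Indeed, if $j\neq0$ then $\nabla\Phi_j\ne0$ for $r\geq 1$ by Lemma~\ref{l:geom}~b), while $j=0$ occurs only for $n=2$, when $\gamma<1$. This proves the claim.

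An expression of degree four is a multiplier applied to a product of expressions of lower degree. After composition with $\chi_1(D)$ this multiplier is smooth. So by Lemma~\ref{l:mult}~a) the bound \eqref{tree} holds for $\chi_1(D)\mathcal E$ also when $n=4$.

Up to errors in $B_{5/2-\delta-\beta}$, the terms $\chi_1(D)F_3$ and $\chi_1(D)F_4$ are thus sums of monomials, each with a factor $\chi_1(\nabla\Phi_j)$. A monomial with $j_-\neq0$ also contains the factor $\zeta$. By \eqref{no4} and $\mathcal N\subset\{\xi_1>0\}$, all of them vanish for $r\ge1$ except those with $j=(1,0)$ or $j=(0,1)$. These are cubic, and for $r\geq 1$ their sum is $W_+U_++\zeta W_-U_-$.
\end{proof}

\section{Wakes and solitary waves}\label{s:proof}

We prove the two theorems together. For Theorem~\ref{t:wake} we take $a=0$ and $\zeta=0$, and for Theorem~\ref{t:sol} we take $p=0$. In both cases we set $d=\|p\|_{\C^0_{5/2}}+\|a\|_{C^2}$. For the construction we may assume that $d>0$.

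\subsection{The construction}
Choose a function $e$ with $\hat e\in C^2_c$ for which the right hand side of \eqref{far}, with the minus sign and $f_1=e$, equals $a$. This can be done with $\|\jx^2e\|_{L^2}\lesssim d$, and then $\|e\|_{B_{5/2-\delta}}\lesssim d$. We set $\epsilon=C_1d$, where $C_1$ is a large constant to be chosen. The implicit constants below do not depend on $C_1$.

\medskip
{\bf STEP 1.} For $\|U\|_{X_0}\lesssim\epsilon$ we define $u=(u_+,u_-)$ by
\begin{equation}\label{system}
\begin{aligned}
u_-&=K_-(W_-U_-+e),\\
u_+&=K_+\big(\chi_1(D)F(w(U),p)-\ell(D)(\zeta u_-)\big),
\end{aligned}
\end{equation}
where $\ell=\chi_3L$ as before. Propositions~\ref{p:lin} and~\ref{p:non} bound $u_-$ in $Y^-_{1/2-\delta}$. The source in the second equation equals $W_+U_++f_1$, where
\begin{equation}\label{f1}
f_1=-\chi_1(D)p+G-[\ell(D),\zeta]u_--\zeta\big(\chi_3^2(D)-1\big)(W_-U_-)-\zeta\chi_3^2(D)e .
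\end{equation}
By Lemma~\ref{l:mult} a) and c) we have $\|f_1\|_{B_{5/2-\delta}}\lesssim d+\epsilon^2$. So Proposition~\ref{p:lin}, with $\nu=\delta$ and $f_0=W_\pm U_\pm$, gives
\begin{equation}\label{Ybound}
\|u_\pm\|_{Y^\pm_{1/2-\delta}}+\sup_{r\le1}|u_\pm|\lesssim d+\epsilon^2 .
\end{equation}
For differences we argue in the same way with $\nu=2\delta$. The integral in \eqref{ray} is then $O(\epsilon r^\delta\|U-U'\|_{X_\delta})$. Therefore
\begin{equation}\label{lip}
\|u-u'\|_{X_\delta}\lesssim\epsilon\|U-U'\|_{X_\delta}.
\end{equation}

\medskip
{\bf STEP 2.} The map $U\to u$ does not preserve $X_0$, because the integral in \eqref{ray} may grow like $\log r$. So we truncate it. Let $T:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$, and set
\[
(\mathcal Tu)_\pm=T_\pm u_\pm,\qquad T_\pm=T\big(\epsilon^{-2}\jx|u_\pm|^2\big).
\]
On the amplitude $b=\jx^{1/2}e^{-i\Phi_\pm}u_\pm$ this acts as the map $b\to T(|b|^2/\epsilon^2)b$. That map is bounded by $2\epsilon$, its first derivatives are $O(1)$, and its second derivatives are $O(\epsilon^{-1})$. Suppose that $u_\pm$ and $u'_\pm$ have norm at most $\epsilon$ in $Y^\pm_{1/2-\delta}$. Then $\nabla b$ and $\nabla b'$ are $O(\epsilon)$ in $B_{1-\delta}$, and the chain rule gives
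\[
\|\mathcal Tu\|_{X_0}\le C_2\epsilon,\qquad\|\mathcal Tu-\mathcal Tu'\|_{X_\delta}\le C_2\|u-u'\|_{X_\delta},
\]
with an absolute constant $C_2$. For the second bound we have used that $\epsilon^{-1}|b-b'|\,|\nabla b'|$ is $O(\|u-u'\|_{X_\delta})$ in $B_{1-2\delta}$.

The ball $\|U\|_{X_0}\le C_2\epsilon$ is complete for the $X_\delta$ distance. If $C_1$ is large and $d$ is small, then by \eqref{Ybound} and \eqref{lip} the map $U\to\mathcal Tu$ is a contraction of this ball. From now on $U$ is its fixed point.

\medskip
{\bf STEP 3.} We remove the truncation. Fix $\theta$, and let $\mathsf a_\pm(r)=r^{1/2}(e^{-i\Phi_\pm}u_\pm)(r\theta)$. Since $U_\pm=T_\pm u_\pm$ and $\frac14-\delta=\frac15$, the formula \eqref{ray} says that $\mathsf a_\pm=\mathsf b_\pm+\mathsf e_\pm$, where
\begin{equation}\label{ode}
\partial_r\mathsf b_\pm=i\mu_\pm T_\pm W_\pm\,(\mathsf b_\pm+\mathsf e_\pm),\qquad \mathsf b_\pm(1)=\alpha^0_\pm,
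\end{equation}
and
\[
|\alpha^0_\pm|+r^{1/5}|\mathsf e_\pm|\lesssim d+\epsilon^2 .
\]
The coefficient $\mu_\pm T_\pm W_\pm$ is $O(\epsilon^2/r)$, which is not integrable. However, it is real, and so
\begin{equation}\label{modulus}
\big|\partial_r|\mathsf b_\pm|\big|\lesssim\epsilon^2r^{-1}|\mathsf e_\pm|\lesssim\epsilon^3r^{-6/5}.
\end{equation}
Together with \eqref{Ybound}, this gives $\jx^{1/2}|u_\pm|\lesssim d+\epsilon^2$ everywhere. We now fix $C_1$ so large that, for small $d$, this yields $\jx^{1/2}|u_\pm|\le\epsilon$. Then $T_\pm=1$ and $U=u$.

Applying $\chi_2(D)L(D)$ to the second equation in \eqref{system}, we obtain
\[
L(D)\chi_2(D)(u_++\zeta u_-)=\chi_1(D)F(w(u),p).
\]
This is the reduced equation \eqref{reduced}. So $\eta=w(u)+v$ solves \eqref{euler}, and $\|\eta\|_{\C^2_{1/2}}\lesssim\epsilon$. The bound for $\nabla\phi$ follows from \eqref{deep}.

If $p=0$ then the solution is smooth, by Schauder estimates. Indeed, if $\eta$ is locally $C^{k,1/2}$, then $\nabla\phi$ and hence the mean curvature are $C^{k-1,1/2}$, so that $\eta$ is locally $C^{k+1,1/2}$.

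\subsection{The far field}
By \eqref{modulus}, the moduli $|\mathsf a_\pm|$ converge uniformly as $r\to\infty$, with an error $O(\epsilon r^{-1/5})$. Hence
\[
\mu_\pm W_\pm=b_\pm(\theta)\,r^{-1}+O(\epsilon^2r^{-6/5}),
\]
with real continuous functions $b_\pm=O(\epsilon^2)$. Then \eqref{ode} gives $\partial_r(r^{-ib_\pm}\mathsf b_\pm)=O(\epsilon^3r^{-6/5})$, and so
\[
\mathsf a_\pm=\tilde\alpha_\pm\,r^{ib_\pm}+O(\epsilon r^{-1/5}),\qquad\tilde\alpha_\pm=\alpha^0_\pm+O(\epsilon^3),
\]
with $\tilde\alpha_\pm$ continuous. We set $\alpha_+=\tilde\alpha_+$ and $\alpha_-=\zeta\tilde\alpha_-$.

To pass from $u$ to $\eta$, we note that $(1-\chi_2(D))u_\pm$ is obtained by applying the multiplier $(1-\chi_2)\chi_3/L\in C_c^\infty$ to the source in \eqref{system}. That source lies in $L^\infty_{3/2}+B_{5/2-\delta}$, so the result is pointwise $O(\epsilon r^{\delta-3/2})$. We also have $[\chi_2(D),\zeta]u_-=O(\epsilon r^{-3/2})$ and $v=O(\epsilon r^{-1})$. This proves \eqref{asympt}.

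By \eqref{far} and the choice of $e$ we have $\alpha^0_-=a+O(\epsilon^3)$. As $\zeta a=a$, it follows that $\alpha_-=a+O(d^3)$.

In the setting of Theorem~\ref{t:wake} we have $\alpha_-=0$, and \eqref{f1} reduces to $f_1=-\chi_1(D)p+G$. Then \eqref{far} gives \eqref{born} for $\alpha=\alpha_+$. Moreover
\[
b_+=\mu_+\,q\,|\alpha|^2,\qquad q=3\mathfrak f(\xi^+,\xi^+,-\xi^+).
\]
Finally, $P\eta=Pu_+$ is $O(d)$ in $Y^+_{1/2-\delta}$. So the left hand side of \eqref{class} is $O(d)$.

\subsection{Uniqueness of the wake}
Let $\eta$ be any solution which satisfies \eqref{class}, with $d\le\epsilon_0$. Then $u=\chi_1(D)\eta$ solves \eqref{reduced}. By \eqref{F-exp}, \eqref{sharp} and \eqref{noquad}, its right hand side $\chi_1(D)F$ is $O(\epsilon_0)$ in $L^\infty_{3/2}$. The same then holds for
\[
u-P\eta=\Big(\frac{(1-\chi_0)\chi_2}{L}\Big)(D)\,\chi_1(D)F
\]
and for its gradient. Hence $U=(u,0)$ is $O(\epsilon_0)$ in $X_0$, and $w(U)=2\Re u$. Propositions~\ref{p:non} and~\ref{p:lin}~c) now show that
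\[
u=K_+\chi_1(D)F(w(U),p).
\]
If $u'$ comes from another such solution, then the proof of \eqref{lip} gives $\|U-U'\|_{X_\delta}\lesssim\epsilon_0\|U-U'\|_{X_\delta}$. For small $\epsilon_0$ we conclude that $u=u'$, and so $\eta=\eta'$. We finally take $d_0$ so small that the solution constructed above satisfies \eqref{class}.

\subsection{The wave resistance}
The two remaining assertions of the theorems are special cases of the identity
\begin{equation}\label{flux}
\int p\,\partial_1\eta\,dx=\sum_\pm\pm\int_{\Sph}\xi_1^\pm\,|\nabla L(\xi^\pm)|\,|\alpha_\pm|^2\,d\theta .
\end{equation}
To prove it we use the momentum flux
\[
S=\int_{-\infty}^\eta\Big(\partial_1\phi\,\nabla_x\phi-\frac12|\nabla\phi|^2e_1\Big)dy+\frac{\partial_1\eta\,\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\Big(\frac{\eta^2}2+\sqrt{1+|\nabla\eta|^2}-1\Big)e_1 .
\]
The three dimensional field $\partial_1\phi\,\nabla\phi-\frac12|\nabla\phi|^2e_1$ is divergence free. Using the two boundary conditions we find that $\dv S=p\,\partial_1\eta$. With a radial cutoff $\Lambda$, equal to $1$ near the origin, the left hand side of \eqref{flux} is thus the limit as $R\to\infty$ of
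\[
-\int S\cdot\nabla\big(\Lambda(x/R)\big)\,dx .
\]

By \eqref{deep} and \eqref{sharp} we have $\nabla\tilde\phi=\Pi H^0(w)+O(\jx^{-1}\langle y\rangle^{-1})$. So $S=S_2(w)+O(\jx^{-3/2})$, where $S_2$ is the quadratic part of $S$, with the velocity given by \eqref{linvel}. The error does not contribute to the limit. For a plane wave $w=2\Re(be^{i\xi\cdot x})$, the mean value of $S_2$ is
\[
|b|^2\Big(\frac{c^2\xi_1^3}{|\xi|^3}\,\xi-\frac{c^2\xi_1^2}{|\xi|}\,e_1+2\xi_1\xi-(1+|\xi|^2)e_1\Big)=|b|^2\big(\xi_1\nabla L-Le_1\big).
\]

After multiplication by $\chi_2$, the symbols in \eqref{linvel} are smooth and decay exponentially as $y\to-\infty$. By \eqref{freeze} we can replace all the multipliers in $S_2(w)$ by their values at $\xi^\pm$. This changes the integral by $O(R^{\delta-1})$. We are left with
\[
\xi_1^+\nabla L(\xi^+)|u_+|^2+\xi_1^-\nabla L(\xi^-)|\zeta u_-|^2
\]
and with terms in $Y_{1-\delta}(\Phi_j)$, $|j|=2$. Since $\nabla\Phi_j\neq0$, one integration by parts shows that the latter contribute $O(R^{\delta-1})$. As $\nabla L(\xi^\pm)=\pm|\nabla L(\xi^\pm)|\,\theta$, we obtain \eqref{flux}. This concludes the proof of Theorems~\ref{t:wake} and~\ref{t:sol}. \qed

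\subsection{Further comments}
The coefficient $q$ also governs small periodic waves $2\Re(be^{i\xi\cdot x})+\dots$, for which \eqref{reduced} reads $L(\xi)=q|b|^2+O(|b|^4)$. Its value, which was not needed above, can therefore be read off from the classical third order expansion \cite{Wilton}:
\begin{equation}\label{q}
q=\frac{k^2(8+k^2+2k^4)}{2(2k^2-1)},\qquad k=|\xi^+(\theta)|.
\end{equation}
This is positive in the range \eqref{speeds}. So the logarithmic correction is present in every direction in which $\alpha\ne0$.

The coefficient \eqref{q} becomes infinite at $k=k_-$ when $c^2=3/\sqrt2$. Thus Theorem~\ref{t:wake} cannot hold in the same form at that speed. Beyond it \eqref{no3} fails, and at still higher speeds $\Sigma$ acquires inflection points, which produce the caustics of Kelvin's pattern. For pure capillary waves there are three-wave resonances and $\Sigma$ passes through the origin. For pure gravity waves $\Sigma$ is unbounded and has inflection points. We do not know whether solitary waves like those in Theorem~\ref{t:sol} exist in these two cases.

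\end{document}
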